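\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Gromov's exponent $1/2$]{Gromov's exponent $\frac12$: isometric immersions in $2n-1$ dimensions and H\"older charts of the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for $n\ge3$ and any $\alpha<\frac12$, every short immersion of a closed Riemannian $n$-manifold into $\R^{2n-1}$ is a uniform limit of $C^{1,\alpha}$ isometric immersions, and likewise for embeddings. For $n=2$ this is the conjectured optimal form of the Nash--Kuiper theorem, which remains open. The exponent is sharp for $C^1$ metrics, and for smooth metrics under boundary conditions. We also show that $\frac12$ is not the threshold in Gromov's companion problem: for some $\alpha>\frac12$ there is a locally $\alpha$-H\"older homeomorphism from Euclidean space onto the Heisenberg group.
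\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact smooth manifold of dimension $n$ with a Riemannian metric $g$, and let $e$ be the Euclidean metric. A $C^1$ immersion $u$ of $M$ into a Euclidean space is \emph{isometric} if $u^\sharp e=g$, that is, $\partial_iu\cdot\partial_ju=g_{ij}$ in coordinates. It is \emph{short} if $g-u^\sharp e$ is positive definite. Our main result is the following.

\begin{theorem}\label{t:main}
Let $M$ be closed, of dimension $n\ge3$, let $g$ be a $C^1$ metric and let $\bar u:M\to\R^{2n-1}$ be a short immersion. For every $\alpha<\frac12$ and $\varepsilon>0$ there is an isometric immersion $u\in C^{1,\alpha}(M,\R^{2n-1})$ with $\|u-\bar u\|_0<\varepsilon$. If $\bar u$ is an embedding, $u$ can be taken to be an embedding.
\end{theorem}

Every closed $n$-manifold immerses in $\R^{2n-1}$ \cite{Whitney}, and every closed $3$-manifold embeds in $\R^5$ \cite{Wall}. A homothety makes these maps short.

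\begin{corollary}
Let $\alpha<\frac12$. Every closed manifold of dimension $n\ge 3$ with a $C^1$ metric has a $C^{1,\alpha}$ isometric immersion in $\R^{2n-1}$. If $n=3$ it has a $C^{1,\alpha}$ isometric embedding in $\R^5$.
\end{corollary}

With $C^1$ in place of $C^{1,\alpha}$, Theorem \ref{t:main} is due to Nash \cite{Nash}, and Kuiper \cite{Kuiper} lowered the codimension to one. In codimension one, the local H\"older version with $\alpha<1/(1+n+n^2)$ was announced by Borisov \cite{Borisov} and proved by Conti, De Lellis and Sz\'ekelyhidi \cite{CDS}. De Lellis, Inauen and Sz\'ekelyhidi \cite{DIS} reached $\frac15$ for disks, and Cao and Sz\'ekelyhidi \cite{CS} extended these results to compact manifolds. The local exponent was then raised to $1/(1+n(n-1))$ by Cao, Hirsch and Inauen \cite{CHI} and to $1/(2n-1)$ by Inauen \cite{Inauen}. In large codimension every $\alpha<1$ is available for regular metrics: see K\"all\'en \cite{Kallen}, Lewicka \cite{Lewicka} for surfaces in $\R^4$, and \cite{CHIL} for codimension $n(n-1)/2+1$. General codimensions are treated in \cite{LL,IL}. To our knowledge, none of these works reaches $\frac12$ in a codimension smaller than $n$.

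\medskip

Codimensions smaller than $n$ are those in which classical rigidity holds. By a theorem of Tompkins \cite{Tompkins}, a flat $n$-torus has no $C^2$ isometric immersion in $\R^{2n-1}$, although the Clifford torus lies in $\R^{2n}$. For positively curved surfaces in $\R^3$, rigidity persists in $C^{1,\alpha}$ for $\alpha>\frac23$ (Borisov; see \cite{CDS}). The authors of \cite{DIS} ask whether a threshold exponent separates flexibility from rigidity, and the value $\frac12$ has been proposed, see \cite{Gromov17,DI}. The flexible half of this conjecture is the statement of Theorem \ref{t:main} for $n=2$. \emph{We do not prove that case}: our construction needs three tangent and two normal directions.

In the following two senses our exponent is optimal. First, there are $C^1$ metrics with no $C^{1,\alpha}$ isometric immersion for any $\alpha>\frac12$ (Remark \ref{r:rough}). Second, $\frac12$ is the exact threshold for smooth metrics once boundary data are prescribed.

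\begin{theorem}\label{t:boundary}
Let $(M,g)$ be smooth and compact, of dimension $n\ge3$, with nonempty boundary. Let $\bar u:M\to\R^{2n-1}$ be a smooth immersion with $\bar u^\sharp e=(1-f)g$, where $f>0$ in the interior, and $f=0$, $\nabla f\neq0$ on $\partial M$. An isometric immersion $u\in C^{1,\alpha}(M,\R^{2n-1})$ with $u=\bar u$ and $\nabla u=\nabla\bar u$ on $\partial M$ exists if $\alpha<\frac12$ and does not exist if $\alpha>\frac12$.
\end{theorem}

The obstruction is the one found by De Lellis and Inauen \cite{DI}. They, and later Cao and Inauen \cite{CI}, proved matching existence results in much higher codimension.

\medskip

The numbers $\frac12$ and $\frac23$ also govern a second problem of Gromov \cite{Gromov96}. Let $\HH^m$ be the Heisenberg group of dimension $2m+1$ with its Carnot--Carath\'eodory distance. For which $\alpha$ is there a locally $\alpha$-H\"older homeomorphism $\R^{2m+1}\to\HH^m$? The identity gives $\alpha=\frac12$. Gromov proved $\alpha\le\frac{m+1}{m+2}$ and conjectured that $\frac12$ is optimal. The two problems are related: for $\alpha>\frac12$ the moving frame of a flat $C^{1,\alpha}$ surface in $\R^3$ is a horizontal H\"older map into $SO(3)$, whose contact structure is locally that of $\HH^1$. One might therefore hope that the second conjecture supports the first. It does not, because it is false.

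\begin{theorem}\label{t:heis}
For every $m\ge1$ there are $\alpha>\frac12$ and a locally $\alpha$-H\"older homeomorphism $\R^{2m+1}\to\HH^m$.
\end{theorem}

Wenger and Young \cite{WY} constructed degree-one maps into $\HH^1$, not required to be injective, for all $\alpha<\frac23$. H\"older embeddings of lower-dimensional balls beyond $\frac12$ are studied by Schikorra \cite{Schikorra}. We know of no earlier homeomorphism. Our $\alpha$ is very close to $\frac12$, and the proof is independent of the rest of the paper.

\section{Main iteration}

Theorems \ref{t:main} and \ref{t:boundary} follow by iterating a single local statement. Fix $n\ge 3$ and set
\[
n_*:=\tfrac12n(n+1),\qquad N_0:=3n_*+5 .
\]
Given a metric $g$ and a map $u$ on an open subset of $\R^n$, we call $D:=g-u^\sharp e$ the \emph{defect} of $u$ and $d:=\frac1n\tr D$ its \emph{size}. The symbols $\tilde D,\tilde d$ and $D_q,d_q$ refer in the same way to maps $\tilde u$ and $u_q$.

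\begin{proposition}\label{p:main}
There is $r=r(n)>0$ such that for every integer $N\ge1$ there are constants $C$ and $\sigma_*$ with the following property. Let $\sigma\ge\sigma_*$ and $\mu>0$, and let $U$ be the open $\mu^{-1}$-neighbourhood of a compact set $\Sigma\subset\R^n$. Let $g\in C^1(U)$ be a metric, let $u\in C^2(U,\R^{2n-1})$, and let $\bar\nu_1,\dots,\bar\nu_{n-1}\in C^1(U,\R^{2n-1})$ be orthonormal. Assume that on $U$
\begin{gather}
|g-e|\le r,\quad |D-de|\le rd,\quad 0<d\le\sigma^{-2N-2},\quad |\nabla u^T\bar\nu_i|\le r,\label{e:h1}\\
|\nabla D|\le\mu d,\qquad |\nabla^2u|\le\mu d^{1/2},\label{e:h2}\\
|\nabla g|\le\sigma^{-N}\mu d,\qquad |\nabla\bar\nu_i|\le\mu d^{1/2}.\label{e:h3}
\end{gather}
Then there are a map $\tilde u\in C^2(U,\R^{2n-1})$, with $\tilde u-u$ compactly supported in $U$, and a function $\tau:U\to[\sigma^{-N},1]$, equal to $\sigma^{-N}$ on $\Sigma$, such that on $U$
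\begin{gather}
|\tilde D-\tau D|\le C\sigma^{-1}\tau d,\label{e:c1}\\
|\nabla\tilde D|\le\tilde\mu\tilde d,\qquad|\nabla^2\tilde u|\le\tilde\mu\tilde d^{1/2},\qquad\text{where }\tilde\mu:=\sigma^{N+N_0}\mu,\label{e:c2}\\
\mu|\tilde u-u|+|\nabla(\tilde u-u)|\le Cd^{1/2}.\label{e:c3}
\end{gather}
\end{proposition}

Thus the defect is divided by $\sigma^N$ while the frequency is multiplied by $\sigma^{N+N_0}$, and $N_0$ does not depend on $N$. For large $N$ the defect is almost inversely proportional to the frequency. The gradient changes by the square root of the defect, and this gives the exponent $\frac12$.

\medskip

Let us describe the construction for $n=3$. The three coordinate directions take turns, and so do the two normal directions. At step $q$ we add a corrugation of frequency proportional to $\sigma^q$, which contributes a metric of size $\sigma^{-q}$ in the direction $x_q$ (indices mod $3$).

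There are two difficulties. The first is that a metric has six entries and we use three directions. We therefore build each corrugation from several waves, tilted by an angle of order $\sigma^{-1}$. It then corrects a whole row of the defect, provided the off-diagonal entries are smaller by a factor $\sigma$. The second is that a corrugation interacts with the earlier ones along the same normal. The largest interaction is with step $q-2$. It has size $\sigma^{-q-1}$ and points in the direction $x_{q-2}=x_{q+1}$, so the next step can remove it. The other entries also have just the size that can be handled when their turn comes, see \eqref{e:table}. If $n>3$, each further coordinate has a normal of its own and receives a weaker corrugation at every step.

Several ingredients are borrowed. Repeated integration by parts comes from \cite{CHI}. Staggering frequencies among several normals, and passing from a quadratic model problem to isometric immersions, appear in \cite{Lewicka,CHIL,IL}. We use the double exponential parameters of \cite{DIS}, and our globalization is a variant of the adapted short maps of \cite{CS}. The new points are the tilted corrugations and the schedule that lets two normals serve three directions.

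\medskip

Section \ref{s:prelim} contains the preliminaries. Proposition \ref{p:main} is reduced to a model problem in Section \ref{s:part1}. This problem is solved in Sections \ref{s:first} and \ref{s:cycle}, and the proof is completed in Section \ref{s:conclusion}. Sections \ref{s:main}, \ref{s:boundary} and \ref{s:heis} prove Theorems \ref{t:main}, \ref{t:boundary} and \ref{t:heis}.

\section{Preliminaries}\label{s:prelim}

\subsection{Notation} We write $\xi\odot\eta=\frac12(\xi\otimes\eta+\eta\otimes\xi)$, and $e_1,\dots,e_n$ is the standard basis. In Sections \ref{s:prelim}--\ref{s:conclusion} constants may depend on $n$, $N$ and the order of differentiation, but never on $\sigma$. For a positive function $A$, a number $\lambda\ge1$ and an index $j$ we write
\begin{align*}
f&=O(A;\lambda)&&\text{if }|\partial^\beta f|\le C_\beta A\lambda^{|\beta|}\text{ for all multi-indices }\beta,\\
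f&=O(A;\lambda,j)&&\text{if }|\partial^\beta f|\le C_\beta A\lambda^{|\beta|}\sigma^{-\beta_j}\text{ for all multi-indices }\beta.
\end{align*}
In the second case the frequency in the direction $x_j$ is only $\lambda/\sigma$. In both classes amplitudes multiply under products. If $f\ge cA^2$ has amplitude $A^2$, then $f^{\pm1/2}$ has amplitude $A^{\pm1}$ in the same class.

For functions $f(x,t)$ that are $2\pi$-periodic in $t$, the notation refers to $x$-derivatives of $f$ and of all its $t$-derivatives, uniformly in $t$. We write $\langle f\rangle$ for the mean in $t$, and $If$ for the primitive in $t$ of $f-\langle f\rangle$ with mean zero.

\subsection{Primitive metrics} We use two classical facts, see \cite{Nash,CDS}.

\begin{lemma}\label{l:primitive}
There are unit vectors $\xi_1,\dots,\xi_{n_*}\in\R^n$, linear forms $L_j$ and $r>0$ such that every symmetric matrix $H$ equals $\sum_jL_j(H)\xi_j\otimes\xi_j$, and $L_j(H)\ge r$ whenever $|H-e|\le3r$.
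\end{lemma}

\begin{lemma}\label{l:nash}
Let $u:M\to\R^{2n-1}$ be a smooth immersion, $\chi$ a smooth function compactly supported in the interior of $M$, $G$ a continuous metric and $\varepsilon>0$. There is a smooth immersion $u'$, equal to $u$ outside $\supp\chi$, with
\[
\|u'-u\|_0+\|u'^\sharp e-u^\sharp e-\chi^2G\|_0<\varepsilon .
\]
If $u$ is an embedding, $u'$ can be taken to be an embedding.
\end{lemma}

The second lemma is one stage of Nash's construction. We decrease $r$ below when necessary, in a way that depends only on $n$.

\subsection{Oscillatory functions} The next identity amounts to two integrations by parts.

\begin{lemma}\label{l:ibp}
Let $\xi\in\R^n$ and $\lambda>0$, and let $F(x,t)$ be smooth and periodic in $t$ with $\langle F\rangle=0$. Let $B_0(x)$ be a smooth function and $B_1(x)$ a smooth vector field. Set
\[
P:=I(F_t^2+\lambda^{-1}FB_0),\qquad G:=I(2F_t\nabla_xF+2FB_1-\nabla_xP),
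\]
and, evaluating at $t=\lambda\xi\cdot x$,
\[
\psi:=\lambda^{-1}F,\qquad\omega:=-\lambda^{-1}P\xi-\lambda^{-2}G .
\]
Then
\begin{multline}\label{e:ibp}
\nabla\psi\otimes\nabla\psi+\sym\nabla\omega+\psi\,(B_0\,\xi\otimes\xi+2\xi\odot B_1)\\
=\langle F_t^2\rangle\,\xi\otimes\xi+2\lambda^{-1}\xi\odot\langle F_t\nabla_xF\rangle+\lambda^{-2}(\nabla_xF\otimes\nabla_xF-\sym\nabla_xG).
\end{multline}
\end{lemma}

\begin{proof}
We have $\nabla\psi=F_t\xi+\lambda^{-1}\nabla_xF$ and
\[
\sym\nabla\omega=-P_t\,\xi\otimes\xi-\lambda^{-1}\xi\odot(\nabla_xP+G_t)-\lambda^{-2}\sym\nabla_xG .
\]
Insert the definitions of $P$ and $G$ and use $\langle F\rangle=\langle P\rangle=0$.
\end{proof}

We now choose $F$ so that the first two terms on the right of \eqref{e:ibp} prescribe a row of a matrix.

\begin{lemma}\label{l:tilt}
Let $\xi=e_a$, and let $j_1,\dots,j_k$ be distinct indices different from $a$. Let $\chi$ be a smooth cutoff and $\Pi$ a smooth positive function. Let $f_0,\dots,f_k$ be smooth, supported in $\{\chi=1\}$, and such that
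\begin{equation}\label{e:small}
|f_0|+\sigma\textstyle\sum_{p\ge1}|f_p|\le\Pi/(2n).
\end{equation}
Set $\eta_0:=-\sum_{p\ge1}e_{j_p}$ and $\eta_p:=e_{j_p}$ for $p\ge 1$, and define
\begin{gather*}
s_0:=\tfrac1{k+1}\big(\Pi-f_0+\sigma\textstyle\sum_{p\ge1}f_p\big),\qquad s_p:=s_0-\sigma f_p\quad(p\geq 1),\\
F(x,t):=\chi\sum_{p=0}^k\frac{\sqrt{2s_p}}{p+1}\sin\Big((p+1)\big(t+\tfrac\lambda\sigma\,\eta_p\cdot x\big)\Big).
\end{gather*}
Then $s_p\ge\Pi/(2n)$ for all $p$, and
\[
\langle F_t^2\rangle e_a\otimes e_a+2\lambda^{-1}e_a\odot\langle F_t\nabla_xF\rangle=(\chi^2\Pi-f_0)\,e_a\otimes e_a-2\sum_{p\ge1}f_p\,e_a\odot e_{j_p}.
\]
\end{lemma}

\begin{proof}
The lower bound follows from \eqref{e:small} and $k+1\le n$. By orthogonality of the harmonics,
\[
\langle F_t^2\rangle=\chi^2\sum_ps_p=\chi^2(\Pi-f_0),\qquad
\langle F_t\nabla_xF\rangle=\frac\lambda\sigma\chi^2\sum_ps_p\eta_p=-\lambda\chi^2\sum_{p\ge1}f_pe_{j_p}.
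\]
Finally, $\chi^2f_p=f_p$.
\end{proof}

\section{Proof of Proposition \ref{p:main}, Part I}\label{s:part1}

\subsection{Scaling and cutoffs} Replacing $u(x)$ by $u(\ell x)/\ell$, and composing $g$ and $\bar\nu_i$ with $x\mapsto \ell x$, we may assume $\mu=\sigma^{-1}$. Then $U$ is the $\sigma$-neighbourhood of $\Sigma$. We always take $\sigma$ large in terms of $n$ and $N$.

Fix cutoffs $\chi_0,\dots,\chi_{N+1}$ with values in $[0,1]$ and $\chi_q=O(1;1)$. We require that $\chi_q=1$ on the closed $q$-neighbourhood of $\Sigma$ and that $\chi_q$ be supported in the open $(q+1)$-neighbourhood. All estimates below are made on the $(N+2)$-neighbourhood of $\Sigma$, outside which nothing is changed.

\subsection{Regularization} Let $\varphi$ be a nonnegative radial mollifier supported in the unit ball, and put
\[
\rho:=(d*\varphi)^{1/2},\qquad v:=u*\varphi,\qquad H:=g*\varphi-v^\sharp e-\sigma^{-N}D*\varphi .
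\]
By \eqref{e:h2} we have $|\nabla\log d|\le\sigma^{-1}$. Hence $\rho^2$ is comparable to $d$ on unit balls, $\rho=O(\rho;1)$ and $\nabla^2v=O(\rho;1)$. The commutator $(u^\sharp e)*\varphi-v^\sharp e$ equals
\[
\frac12\iint\varphi(x-y)\varphi(x-y')\big(\nabla u(y)-\nabla u(y')\big)^T\big(\nabla u(y)-\nabla u(y')\big)\,dy\,dy',
\]
so it is $O(\sigma^{-2}\rho^2;1)$. Since $H$ is the sum of this commutator and $(1-\sigma^{-N})D*\varphi$,
\begin{equation}\label{e:H}
H=O(\rho^2;1),\qquad|H-\rho^2e|\le2r\rho^2 .
\end{equation}

Project the fields $\bar\nu_i*\varphi$ on the normal space of $v$ and apply the Gram--Schmidt process. For small $r$ this gives an orthonormal normal frame $\nu_1,\dots,\nu_{n-1}$ of $v$. Set
\[
T:=\nabla v(\nabla v^T\nabla v)^{-1},\qquad h_i:=2\sym(\nabla v^T\nabla\nu_i).
\]
Both $\nu_i$ and $T$ are smooth functions of $\nabla v$ and the $\bar\nu_j*\varphi$. By \eqref{e:h2} and \eqref{e:h3},
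\begin{equation}\label{e:frames}
\nabla\nu_i,\ \nabla T,\ h_i=O(\rho;1).
\end{equation}

\subsection{The model problem} For $\phi=(\phi_1,\dots,\phi_{n-1})$ and a vector field $w$ define
\[
\cQ(\phi,w):=\sum_i(\nabla\phi_i\otimes\nabla\phi_i+\phi_ih_i)+\sym\nabla w .
\]
Our frequencies are
\[
\kappa:=\sigma^{3n_*},\qquad\lambda_q:=\sigma^{q+3}\kappa\quad(q\in\Z).
\]

\begin{proposition}\label{p:model}
There are smooth $\phi$ and $w$, supported in $\supp\chi_N$, such that $\cQ(\phi,w)=\chi_0^2H+R+E$, where
\begin{gather}
|R|\le C\sigma^{-1}(1-\chi_0^2)\rho^2,\quad|\nabla R|\le C\rho^2,\quad E=O(\sigma^{-N-1}\rho^2;\lambda_N),\label{e:m1}\\
|\phi|+|\nabla\phi|\le C\rho,\qquad|\nabla^2\phi|\le C\sigma^{-N/2}\lambda_N\rho,\label{e:m2}\\
|w|+|\nabla w|\le C\rho^2,\qquad|\nabla^2w|\le C\lambda_N\rho^2 .\label{e:m3}
\end{gather}
\end{proposition}

We start from $\phi=0$, $w=0$ and repeat one operation. To \emph{add $(\psi,\omega)$ to the component $i$} means to replace $\phi_i$ by $\phi_i+\psi$ and $w$ by $w+\omega-2\psi\nabla\phi_i$. This increases $\cQ$ by
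\begin{equation}\label{e:add}
\nabla\psi\otimes\nabla\psi+\sym\nabla\omega+\psi\,(h_i-2\nabla^2\phi_i),
\end{equation}
where $\phi_i$ denotes the value before the replacement.

\section{The first perturbations}\label{s:first}

From now on the letter $z$ stands for an index in $\{4,\dots,n\}$. For $n=3$ there is no such index. Given $q$, let $a,b,c\in\{1,2,3\}$ be the residues of $q,q+1,q+2$ modulo $3$.

A corrugation can only increase the metric, so we set aside a reserve for each later step:
\[
\Pi_q:=C_q\sigma^{-q}\rho^2\Big(e_a\otimes e_a+\sigma^{-1}\sum_ze_z\otimes e_z\Big),\qquad1\le q\le N.
\]
The constants $C_q\ge1$ are chosen in Section \ref{s:cycle}, and afterwards $\sigma$ is taken so large that $\sum_q|\Pi_q|\le r\rho^2$. By \eqref{e:H} and Lemma \ref{l:primitive},
\[
H':=H-\sum_{q=1}^N\Pi_q=\sum_{j=1}^{n_*}b_j^2\,\xi_j\otimes\xi_j,\qquad b_j=O(\rho;1).
\]
The constants in this estimate do not depend on the $C_q$, so the order of the choices is not circular.

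For $j=1,\dots,n_*$ apply Lemma \ref{l:ibp} with
\[
\xi=\xi_j,\qquad\lambda=\sigma^{3j},\qquad F=\sqrt2\chi_0b_j\sin t,\qquad B_0=0,\qquad B_1=0,
\]
and add the resulting pair to the component $1$. Here $\langle F_t^2\rangle=\chi_0^2b_j^2$ and $\langle F_t\nabla_xF\rangle=0$. The last term of \eqref{e:ibp} is $O(\sigma^{-6j}\rho^2;\sigma^{3j})$. Before the $j$-th addition we have $h_1-2\nabla^2\phi_1=O(\sigma^{3j-3}\rho;\sigma^{3j-3})$, so the last term of \eqref{e:add} is $O(\sigma^{-3}\rho^2;\sigma^{3j})$. After these $n_*$ additions,
\begin{equation}\label{e:start}
\cQ=\chi_0^2H'+E_0,\qquad E_0=O(\sigma^{-3}\rho^2;\kappa),\qquad h_i-2\nabla^2\phi_i=O(\kappa\rho;\kappa),
\end{equation}
and $E_0$ is supported in $\supp\chi_0$.

\section{The cyclic perturbations}\label{s:cycle}

\subsection{The inductive statement} For given $q$ define exponents $\theta_{ij}$ as follows. If $i\ge4$ or $j\geq 4$, then $\theta_{ij}=3$. The others are
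\begin{equation}\label{e:table}
\begin{pmatrix}\theta_{aa}&\theta_{ab}&\theta_{ac}\\\theta_{ba}&\theta_{bb}&\theta_{bc}\\\theta_{ca}&\theta_{cb}&\theta_{cc}\end{pmatrix}
=\begin{pmatrix}3&2&3\\2&1&2\\3&2&2\end{pmatrix}.
\end{equation}
We call a symmetric matrix field $X$ \emph{$q$-small} if, for all $i,j$ and $z$,
\begin{equation}\label{e:qsmall}
X_{ij}=O(\sigma^{-q-\theta_{ij}}\rho^2;\lambda_q,b),\qquad\partial_zX=O(\kappa\rho^2;\lambda_q,b).
\end{equation}
Since $\sigma^{-q-3}\lambda_q=\kappa$, every field of class $O(\sigma^{-q-3}\rho^2;\lambda_q,b)$ is $q$-small. In particular $E_0$ is $0$-small. We show that after step $q$
\begin{equation}\label{e:ind}
\cQ=\chi_0^2H'+\sum_{p=1}^q\chi_p^2\Pi_p+E_q,\qquad E_q\text{ is $q$-small},\qquad\supp E_q\subset\supp\chi_q .
\end{equation}

Let $1\le q\le N$ and abbreviate $E=E_{q-1}$. The triple attached to $q-1$ is $(c,a,b)$. The entries of $E$ are therefore of class $O(\,\cdot\,;\lambda_{q-1},a)$, with the amplitudes
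\begin{equation}\label{e:old}
\begin{aligned}
&\sigma^{-q}\rho^2&&\text{for }E_{aa},\\
&\sigma^{-q-1}\rho^2&&\text{for }E_{ab},\,E_{ac},\,E_{bb},\\
&\sigma^{-q-2}\rho^2&&\text{for all other entries.}
\end{aligned}
\end{equation}
Step $q$ will cancel the rows and columns with the indices $a$ and $z\ge 4$. What remains of $E$ consists of $E_{bb}$, $E_{bc}$ and $E_{cc}$, and is $q$-small by \eqref{e:old} and \eqref{e:table}. It suffices to check that all new errors are $q$-small.

We will use the following observation. If $f(x,t)=O(A;\lambda_{q-1})$ and $j\ne b$, then $f(x,\lambda_qx_j)=O(A;\lambda_q,b)$.

\subsection{The main corrugation} Apply Lemma \ref{l:tilt} with $\xi=e_a$, $\lambda=\lambda_q$, $\chi=\chi_q$, $(j_1,j_2)=(b,c)$ and
\[
\Pi=C_q\sigma^{-q}\rho^2,\qquad(f_0,f_1,f_2)=(E_{aa},E_{ab},E_{ac}).
\]
By \eqref{e:old}, condition \eqref{e:small} holds if $C_q$ is large in terms of the constants in the estimates for $E$.

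Put $A:=\sigma^{-q/2}\rho$. The phases of $F$ depend on $x$ only through $x_b$ and $x_c$, with frequency $\lambda_{q-1}$. Moreover $\partial_z(\sigma E)$ has amplitude $\sigma\kappa\rho^2=A^2\lambda_{q-2}$. Hence
\begin{equation}\label{e:F}
F=O(A;\lambda_{q-1},a),\qquad\partial_zF=O(A\lambda_{q-2};\lambda_{q-1},a).
\end{equation}
Let $(\psi_q,\omega_q)$ be given by Lemma \ref{l:ibp} with $B_0=0$ and $B_1=0$. Add it to the component $i=1$ if $q$ is odd, and to $i=2$ if $q$ is even. By Lemma \ref{l:tilt} this adds $\chi_q^2\Pi\,e_a\otimes e_a$ to $\cQ$ and cancels $E_{aa}$, $E_{ab}$ and $E_{ac}$. It creates two errors.

\medskip

\noindent{\bf The last term of \eqref{e:ibp}.} Its $(j,k)$ entry is $\lambda_q^{-2}$ times a bilinear expression in $F$, in which $\partial_{x_j}$ and $\partial_{x_k}$ each act once. Every $x$-derivative costs at most $\lambda_{q-1}$. By \eqref{e:F}, if one of the derivatives is $\partial_a$ or some $\partial_z$, then one of the factors $\lambda_{q-1}$ improves to $\lambda_{q-2}$.

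All entries thus have amplitude $\sigma^{-q-2}\rho^2$, and those in the rows $a$ and $z$ have amplitude $\sigma^{-q-3}\rho^2$. The $\partial_z$-derivative of any entry has amplitude $\sigma^{-q-2}\lambda_{q-2}\rho^2\le\kappa\rho^2$. This error is $q$-small.

\medskip

\noindent{\bf The last term of \eqref{e:add}.} We have $\psi_q=O(A/\lambda_q;\lambda_q,b)$. By \eqref{e:start}, $h_i$ and the perturbations of Section \ref{s:first} contribute $O(\sigma^{-3q/2-3}\rho^2;\lambda_q,b)$, which is $q$-small.

It remains to consider $\psi_q\nabla^2\psi_p$ with $p=q-2l\ge1$ and $l\ge 1$. Let $a'\in\{1,2,3\}$ be the residue of $p$. By \eqref{e:F} at step $p$, the entries of $\nabla^2\psi_p$ are of class $O(\sigma^{-p/2-\vartheta}\lambda_p\rho;\lambda_p)$, where
\begin{itemize}
\item $\vartheta=0$ for the entry $(a',a')$;
\item $\vartheta=1$ for the entries $(a',j)$ and $(j,a')$ with $j\le3$, $j\ne a'$;
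\item $\vartheta=2$ for all other entries.
\end{itemize}
The corresponding entries of $\psi_q\nabla^2\psi_p$ have amplitude $\sigma^{-q-l-\vartheta}\rho^2$, so we need $l+\vartheta\ge\theta_{jk}$.

If $l=1$, then $a'=b$. We obtain $l+\vartheta=1$ at $(b,b)$, the value $2$ at $(a,b)$ and $(b,c)$, and $3$ elsewhere. If $l=2$, then $a'=c$. We obtain $2$ at $(c,c)$ and at least $3$ elsewhere. If $l\ge3$ there is nothing to check. In each case \eqref{e:table} is respected.

Finally, $\partial_z$ costs at most $\lambda_{q-2}$ on either factor. So $\partial_z(\psi_q\nabla^2\psi_p)$ has amplitude $\sigma^{-q-1}\lambda_{q-2}\rho^2=\kappa\rho^2$. This error is $q$-small as well.

\subsection{The remaining directions} For each $z$ apply Lemma \ref{l:tilt} with $\xi=e_z$, $\lambda=\lambda_q$, $\chi=\chi_q$, the indices $j_p=p$ for $1\le p<z$, and
\[
\Pi=C_q\sigma^{-q-1}\rho^2,\qquad f_0=E_{zz},\qquad f_p=E_{zp}.
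\]
Again \eqref{e:small} follows from \eqref{e:old} for large $C_q$, and we now fix $C_q$. With $A':=\sigma^{-(q+1)/2}\rho$ we have $F=O(A';\lambda_{q-1})$.

We use the component $z-1$, which contains only the earlier corrugations in the direction $e_z$. Write
\[
h_{z-1}-2\nabla^2\phi_{z-1}=B_0\,e_z\otimes e_z+2e_z\odot B_1+B_2,
\]
where $B_1\perp e_z$ and $B_2e_z=0$. The corrugation of step $p<q$ has the form $\lambda_p^{-1}F'(x,\lambda_px_z)$ with $F'=O(\sigma^{-(p+1)/2}\rho;\lambda_{p-1})$. Since $\sigma^{-p/2}\lambda_p$ increases with $p$, and $\rho\le A'\lambda_{q-2}$, it follows that
\[
B_k=O(A'\lambda_{q-k};\lambda_{q-1}),\qquad k=0,1,2 .
\]
Let $(\psi,\omega)$ be given by Lemma \ref{l:ibp} with these $B_0$ and $B_1$, and add it to the component $z-1$. This adds $\chi_q^2\Pi\,e_z\otimes e_z$ to $\cQ$ and cancels the entries $E_{zj}$ with $j\le z$.

Here $P=O(A'^2;\lambda_{q-1})$ and $G=O(A'^2\lambda_{q-1};\lambda_{q-1})$. The new errors are $\psi B_2$ and the last term of \eqref{e:ibp}. Both are $O(\sigma^{-2}A'^2;\lambda_q,b)$, and $\sigma^{-2}A'^2=\sigma^{-q-3}\rho^2$. So they are $q$-small, and \eqref{e:ind} is proved.

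\subsection{Proof of Proposition \ref{p:model}} After step $N$ set
\[
E:=E_N,\qquad R:=\sum_{q=1}^N(\chi_q^2-\chi_0^2)\Pi_q .
\]
Then \eqref{e:m1} follows from \eqref{e:ind} and $0\le\chi_q^2-\chi_0^2\le1-\chi_0^2$.

Every pair that we added satisfies $\psi=O(A/\lambda;\lambda)$ and $\omega=O(A^2/\lambda;\lambda)$ for some $A\le\rho$ and $\lambda\le\lambda_N$ with $A\lambda\le\sigma^{-N/2}\lambda_N\rho$. In each component the frequencies increase, so $\psi\nabla\phi_i=O(\rho^2/\lambda;\lambda)$. Summing over the finitely many additions gives \eqref{e:m2} and \eqref{e:m3}.\qed

\section{Proof of Proposition \ref{p:main}, Conclusion}\label{s:conclusion}

Put $y:=v-u$ and define
\[
\hat u:=u+\chi_{N+1}y,\qquad\tilde u:=\hat u+\sum_i\phi_i\nu_i+\tfrac12Tw,\qquad\tau:=1-\chi_0^2+\sigma^{-N}\chi_0^2 .
\]

We first estimate $E':=u^\sharp e-\hat u^\sharp e$. The products $\partial_ku\cdot\partial_i\partial_ju$ are linear combinations of first derivatives of $u^\sharp e=g-D$, and so are bounded by $C\sigma^{-1}\rho^2$. With \eqref{e:h2} this yields
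\[
|\nabla u(x)^T\nabla^2u(x')|\le C\sigma^{-1}\rho^2(x)\qquad\text{for }|x-x'|\le1 .
\]
By Taylor's formula and the symmetry of $\varphi$, each of $y$, $\nabla y$ and $\nabla^2y$ at $x$ is an integral of $\nabla^2u$ against a measure of bounded mass on the closed unit ball around $x$. Hence, for $k\le2$,
\[
|\nabla^ky|\le C\sigma^{-1}\rho,\qquad|\nabla u^T\nabla^ky|\le C\sigma^{-1}\rho^2 .
\]
Expanding $\hat u^\sharp e$ we conclude that $|E'|+|\nabla E'|\le C\sigma^{-1}\rho^2$.

Near the supports of $\phi$ and $w$ we have $\hat u=v$. Since $\nabla v^T\nu_i=0$, $\nabla v^TT=e$ and the $\nu_i$ are orthonormal,
\[
\tilde u^\sharp e=\hat u^\sharp e+\cQ(\phi,w)+E'' .
\]
Here $E''$ consists of $\sym(\nabla v^T(\nabla T)w)$ and of the products of two terms from the list
\[
\nu_i\otimes\nabla\phi_i,\qquad\phi_i\nabla\nu_i,\qquad \tfrac12T\nabla w,\qquad\tfrac12(\nabla T)w
\]
in which at least one factor is not of the first kind. By \eqref{e:frames}, \eqref{e:m2}, \eqref{e:m3} and $\rho\le C\sigma^{-N-1}$,
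\[
|E''|+\lambda_N^{-1}|\nabla E''|\le C\rho^3\le C\sigma^{-N-1}\rho^2 .
\]

On $\supp\chi_0$ we have $D+E'=g-v^\sharp e=H+g-g*\varphi+\sigma^{-N}D*\varphi$. Therefore
\[
\tilde D=(1-\chi_0^2)(D+E')+\chi_0^2\big(g-g*\varphi+\sigma^{-N}D*\varphi\big)-R-E-E'' .
\]
By \eqref{e:h2} and \eqref{e:h3}, $|D-D*\varphi|\le C\sigma^{-1}d$ and $|g-g*\varphi|\le C\sigma^{-N-1}d$. Together with \eqref{e:m1} this gives \eqref{e:c1}. In particular $\tilde d\ge\frac12\sigma^{-N}d$.

The formulas for $\tilde D$ and $\tilde u$ also give
\[
|\nabla\tilde D|\le C\sigma^{-N}\lambda_Nd,\qquad|\nabla^2\tilde u|\le C\sigma^{-N/2}\lambda_Nd^{1/2}.
\]
Since $\tilde\mu=\sigma\lambda_N$, these imply \eqref{e:c2} for large $\sigma$. Finally, \eqref{e:c3} follows from the bounds on $y$, $\phi$ and $w$.\qed

\section{Proof of Theorem \ref{t:main}}\label{s:main}

\subsection{Step 1: parameters} Choose $r'=r'(n)>0$ such that the conditions $|g-e|\le r'$ and $|D-\bar dg|\le r'\bar d$, for a number $\bar d>0$, imply the first two inequalities of \eqref{e:h1} and $d\le2\bar d$. Cover $M$ by compact sets $K^1,\dots,K^J$, each in the interior of a closed coordinate ball on which $|g-e|\le r'$.

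Fix $\gamma\in(1,\frac54)$ with $2\alpha\gamma^{3J}<1$, and then $N$ with $1+N_0/N<\gamma$. Set
\[
\delta_q:=\delta_0^{\gamma^q},\qquad\sigma_q:=(2\delta_q/\delta_{q+1})^{1/N}.
\]
If $\delta_0$ is small, then for all $q$ we have $\sigma_q\ge\sigma_*$ and
\begin{equation}\label{e:par}
\sigma_q^{N+N_0}\le\delta_q^{-(\gamma-1)\gamma^2}\le\delta_q^{-1/2}.
\end{equation}
Moreover $J\sum_q(\sigma_q^{-1}+\delta_q^{1/2})$ is as small as we wish. We fix such a $\delta_0$, depending only on $n$, $J$ and $\alpha$.

\subsection{Step 2: first approximation} We may assume that $\bar u$ is smooth. Let $\eta\le\delta_0/2$ be small. Lemma \ref{l:nash}, with $\chi=1$ and $G=g-\bar u^\sharp e-\eta g$, gives a smooth immersion $\underline u$ with $\|\underline u-\bar u\|_0<\varepsilon/2$ and
\begin{equation}\label{e:init}
|g-\underline u^\sharp e-f_0g|_g\le\eta f_0,\qquad0\le f_0\le\eta ,
\end{equation}
where $f_0\equiv\eta$. It is an embedding if $\bar u$ is one. On each coordinate ball fix a smooth orthonormal normal frame $\bar\nu_i$ of $\underline u$.

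We will apply Proposition \ref{p:main} once for each chart and each $q$, with $\sigma=\sigma_q$, on a set where $d\le\delta_q$. One application multiplies the defect by $\tau\le1$, up to a relative error $C/\sigma_q$, and changes the gradient by at most $C\delta_q^{1/2}$. By the choice of $\delta_0$ and $\eta$, all the maps below therefore have the following properties in every chart:
\begin{itemize}
\item[(i)] at each point either $D=0$, or $|D-\bar dg|\le r'\bar d$ for some $\bar d\in(0,\eta]$; in particular $d\le\delta_0$;
\item[(ii)] $|\nabla u-\nabla\underline u|\le\min\{r,\frac14\}$.
\end{itemize}
In view of \eqref{e:par}, hypothesis \eqref{e:h1} then holds wherever $0<d\le\delta_q$.

\subsection{Step 3: one chart} Say that $u\in C^{1,\alpha}$ is \emph{$s$-adapted} if it is $C^2$ on the open set $\{D\ne0\}$ and there, for some constant $A$,
\[
\Omega:=\max\big\{|\nabla D|/d,\ |\nabla^2u|/d^{1/2}\big\}\le Ad^{-s}.
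\]
For $s\ge1$ this does not depend on the charts. The map $\underline u$ is $1$-adapted.

Let $u_0$ be $s$-adapted with $1\le s\le\gamma^{3J-3}$, and let $K$ be one of the sets $K^j$. We construct a $\gamma^3s$-adapted map, arbitrarily close to $u_0$ in $C^0$, whose defect vanishes exactly on $K\cup\{D_0=0\}$. We work in the chart containing $K$ and set
\[
\mu_q:=B\delta_q^{-\gamma^2s},
\]
with $B$ large. By \eqref{e:par}, $\mu_{q+1}\ge\sigma_q^{N+N_0}\mu_q$. Let $K_q$ be the closed $2\mu_q^{-1}$-neighbourhood of $K$, which lies in the chart for large $B$.

We define maps $u_q$ with $d_q\le\delta_q$ on $K_q$. Given $u_q$, let
\[
\Sigma_q:=K_{q+1}\cap\{d_q\ge\delta_{q+1}/2\},
\]
and let $U_q\subset K_q$ be its open $\mu_q^{-1}$-neighbourhood. We claim that
\begin{equation}\label{e:omega}
\Omega_q\le\mu_q\qquad\text{on }\{d_q\ge\delta_{q+1}/8\}.
\end{equation}
If a point lies in some $U_p$ with $p<q$, take the largest such $p$. Then \eqref{e:c2} gives $\Omega_q\le\mu_{p+1}\le\mu_q$ there. At the remaining points $\Omega_q=\Omega_0\le A(\delta_{q+1}/8)^{-s}\le\mu_q$, if $B$ is large. This proves \eqref{e:omega}.

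Thus $|\nabla\log d_q|\le\mu_q$ on $\{d_q\ge\delta_{q+1}/8\}$. Following segments issuing from $\Sigma_q$, we see that $d_q>\delta_{q+1}/8$ on $U_q$. So \eqref{e:h2} holds on $U_q$ with $\mu=\mu_q$. Since $\gamma^2\ge2\gamma-1$, we also have on $U_q$
\[
\sigma_q^{-N}\mu_qd_q\ge\tfrac B{16}\,\delta_q^{2\gamma-1-\gamma^2s}\ge\tfrac B{16}.
\]
This gives \eqref{e:h3} for large $B$, independently of $q$.

Let $u_{q+1}$ be the map given by Proposition \ref{p:main}, extended by $u_q$ outside $U_q$. By \eqref{e:c1}, $d_{q+1}\le2d_q$ everywhere, and $d_{q+1}\le2\sigma_q^{-N}\delta_q=\delta_{q+1}$ on $\Sigma_q$. Hence $d_{q+1}\le\delta_{q+1}$ on $K_{q+1}$, which closes the induction.

By \eqref{e:h2}, \eqref{e:c2}, \eqref{e:c3} and interpolation,
\[
\|u_{q+1}-u_q\|_0\le CB^{-1}\delta_q^{1/2},\qquad\|u_{q+1}-u_q\|_{C^{1,\alpha}}\le CB^\alpha\delta_q^{1/2-\alpha\gamma^3s}.
\]
Since $\alpha\gamma^3s<\frac12$, the sequence converges in $C^{1,\alpha}$. The limit $u_\infty$ is as close to $u_0$ in $C^0$ as we wish. Its defect vanishes on $K$, and its $1$-jet agrees with that of $u_0$ on $\{D_0=0\}$.

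Near a point outside $K$ only finitely many modifications occur, and each of them keeps a nonzero defect positive definite. Suppose that $p$ is the last index for which the point lies in $U_p$. Then $d_\infty\le2\delta_p$ there, and
\[
\Omega_\infty\le\mu_{p+1}=B\delta_p^{-\gamma^3s}\le B(d_\infty/2)^{-\gamma^3s}.
\]
At points that lie in no $U_p$ the original bound persists. So $u_\infty$ is $\gamma^3s$-adapted.

\subsection{Step 4: conclusion} Starting from $\underline u$, apply Step 3 to $K^1,\dots,K^J$ in turn. We obtain an isometric immersion $u\in C^{1,\alpha}$ with $\|u-\underline u\|_0$ as small as we wish.

Suppose that $\underline u$ is an embedding. By (ii), $u$ is injective on every coordinate ball on which $\nabla\underline u$ oscillates by less than $\frac18$. So there is a radius, depending only on $\underline u$, below which $u$ separates points. Pairs of points at larger distance are separated by $\underline u$ with a positive margin. They are separated by $u$ once $\|u-\underline u\|_0$ is small.\qed

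\section{Proof of Theorem \ref{t:boundary}}\label{s:boundary}

Let $\alpha<\frac12$. We repeat Section \ref{s:main}, allowing half-balls as charts. In Step 2 choose a smooth $\zeta:\R\to[0,1]$ that vanishes on $(-\infty,\eta/2]$ and equals $1$ on $[\eta,\infty)$. Put
\[
\chi:=\zeta(f)\,(f-\eta/4)^{1/2},\qquad f_0:=f-\chi^2 ,
\]
with $\chi=0$ where $\zeta(f)=0$. Then $f_0\le\eta$ everywhere, and $f_0\ge\eta/4$ on $\supp\chi$. Lemma \ref{l:nash} with $G=g$ gives a smooth $\underline u$ that satisfies \eqref{e:init} and equals $\bar u$ near $\partial M$.

The defect vanishes on $\partial M$. The segment argument of Step 3 therefore shows that the sets $U_q$ stay away from $\partial M$, and the rest of the proof is unchanged. The limit has the same $1$-jet as $\bar u$ on $\partial M$.

Conversely, let $u\in C^{1,\alpha}$ be as in the statement. Near a boundary point take coordinates in which $M=\{x_n\ge0\}$. The difference $y:=u-\bar u$ satisfies $|\nabla y|\le Cx_n^\alpha$ and $|y|\le Cx_n^{1+\alpha}$. Moreover
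\[
fg_{11}=2\,\partial_1\bar u\cdot\partial_1y+|\partial_1y|^2 .
\]
Integrate over $\{x_n=t\}$ against a nonnegative, nonzero test function of $(x_1,\dots,x_{n-1})$, and integrate by parts in the first term on the right. This gives $ct\le C(t^{1+\alpha}+t^{2\alpha})$ for small $t>0$, with $c>0$. Hence $\alpha\le\frac12$.\qed

\begin{remark}\label{r:rough}
Let $g=e+k(x_1)\,e_2\otimes e_2$ with $k>0$, and let $u\in C^{1,\alpha}$ be isometric, with $\frac12<\alpha<1$. Denote mollification at scale $\ell$ by a subscript. The commutator formula of Section \ref{s:part1} gives $|\nabla^2(g_\ell-u_\ell^\sharp e)|\le C\ell^{2\alpha-2}$. For $G=u_\ell^\sharp e$, the Gauss identity gives
\[
|\partial_{11}G_{22}+\partial_{22}G_{11}-2\partial_{12}G_{12}|\le C|\nabla^2u_\ell|^2\le C\ell^{2\alpha-2}.
\]
So $|k_\ell''|\le C\ell^{2\alpha-2}$, which means that $k'$ is locally $(2\alpha-1)$-H\"older. If $k'$ is continuous but not locally H\"older, no such $u$ exists in any codimension. This kind of obstruction goes back to \cite{Kallen}.
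\end{remark}

\section{Proof of Theorem \ref{t:heis}}\label{s:heis}

The notation of this section is independent of the preceding ones. We realize $\HH^m$ as $\R^m\times\R^m\times\R$ with the product
\[
(x,y,z)(x',y',z')=(x+x',\,y+y',\,z+z'+x\cdot y').
\]
The forms $dx$, $dy$ and $\theta:=dz-x\cdot dy$ are left invariant. For a tangent vector $V$ put $V_H:=(dx(V),dy(V))$. The Carnot--Carath\'eodory distance $d_c$ is the infimum of $\int|\dot c_H|$ over curves $c$ with $\theta(\dot c)=0$. The dilation $\delta_R(x,y,z)=(Rx,Ry,R^2z)$ multiplies $d_c$ by $R$.

We also use the left-invariant norm $\|V\|:=4|V_H|+|\theta(V)|$. Its distance $d_*$ satisfies $d_*\le4d_c$ and is locally bi-Lipschitz equivalent to the Euclidean one. For $R\ge1$ the Lipschitz constant of $\delta_R$ for $d_*$ is $R^2$, which accounts for the exponent $\frac12$. We lower this constant by winding the vertical lines into thin helices. Loops are used for the same purpose in \cite{WY}. We then conjugate the perturbed map to $\delta_R$, as in Shub's theorem on expanding maps \cite{Shub}.

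\subsection{Step 1: a periodic diffeomorphism} Choose finitely many real functions $\eta_1,\dots,\eta_{k_0}\in C_c^\infty(\R^m)$, each supported in a cube of side less than $1$, with
\[
\pi\sum_k\sum_{l\in\Z^m}k\,\eta_k(x+l)^2\equiv1 .
\]
Define real functions $a$ and $b$ by
\[
a+ib:=\sum_k\sum_{l\in\Z^m}\eta_k(x+l)\,e^{2\pi ik(z+l\cdot y)} .
\]
They are invariant under left translation by the cocompact lattice $\Z^{2m+1}$. For given $x$ and $k$ at most one $l$ contributes, so Parseval's identity gives $\int_0^1a\,\partial_zb\,dz=1$ for all $(x,y)$. Let $c$ be the solution of $\partial_zc=a\,\partial_zb-1$ with mean zero in $z$. It is smooth and lattice invariant as well.

For small $\epsilon>0$ set
\[
S(p):=p\cdot\big(\epsilon a(p)e_1,\ \epsilon b(p)e_1,\ \epsilon^2c(p)\big).
\]
A direct computation gives $S^*dx=dx+\epsilon e_1\,da$, $S^*dy=dy+\epsilon e_1\,db$ and
\[
S^*\theta=\theta+\epsilon(b\,dx_1-a\,dy_1)+\epsilon^2(dc-a\,db).
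\]
In particular $S^*\theta(\partial_z)=1-\epsilon^2$. In the left-invariant coframe all coefficients are lattice invariant, hence bounded. We can therefore fix $\epsilon\in(0,1)$ so small that, for all $V$,
\begin{equation}\label{e:dS}
\begin{gathered}
|(dS\,V)_H|\le2|V_H|+|\theta(V)|,\qquad\|dS\,V\|\ge\tfrac12\|V\|,\\
|\theta(dS\,V)|\le|V_H|+(1-\epsilon^2)|\theta(V)|.
\end{gathered}
\end{equation}
Moreover $d_c(S(p),p)\le C_1$ for all $p$. So $S$ is a proper local diffeomorphism of $\R^{2m+1}$, and hence a diffeomorphism.

\subsection{Step 2: an expanding map} Let $R:=8\epsilon^{-2}$ and $\Phi:=\delta_R\circ S$. By \eqref{e:dS},
\[
\|d\Phi\,V\|\le\big(2R+\tfrac14R^2\big)\,4|V_H|+\big(4R+(1-\epsilon^2)R^2\big)|\theta(V)|\le L\|V\|,
\]
where $L:=(1-\frac12\epsilon^2)R^2<R^2$. Also $\|d\Phi\,V\|\ge\frac R2\|V\|$. Since $\Phi$ is a diffeomorphism,
\begin{equation}\label{e:Phi}
\tfrac R2\,d_*(p,p')\le d_*(\Phi(p),\Phi(p'))\le L\,d_*(p,p').
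\end{equation}

\subsection{Step 3: the conjugacy} Set $F_q:=\delta_R^{-q}\circ\Phi^q$. Since $F_{q+1}=\delta_R^{-q}\circ S\circ\Phi^q$, we have $d_c(F_{q+1},F_q)\le C_1R^{-q}$. The maps $F_q$ thus converge uniformly to a continuous map $F$ with $d_c(F,F_q)\le2C_1R^{-q}$. Consequently, for all $p$, $p'$ and $q$,
\begin{equation}\label{e:conj}
\big|R^qd_c(F(p),F(p'))-d_c(\Phi^q(p),\Phi^q(p'))\big|\le4C_1 .
\end{equation}

Suppose that $L^{-q-1}<d_*(p,p')\le L^{-q}$ for some $q\ge0$. By \eqref{e:Phi}, $d_*(\Phi^q(p),\Phi^q(p'))\le1$. By left invariance and compactness, $d_c(\Phi^q(p),\Phi^q(p'))$ is then bounded by a constant $C_2$. Now \eqref{e:conj} gives
\[
d_c(F(p),F(p'))\le(C_2+4C_1)R^{-q}\le C\,d_*(p,p')^\alpha,\qquad\alpha:=\frac{\log R}{\log L}>\frac12 .
\]

If $F(p)=F(p')$, then \eqref{e:Phi} and \eqref{e:conj} give $(R/2)^qd_*(p,p')\le16C_1$ for all $q$, so $p=p'$. Thus $F$ is injective. It is proper, because it stays at bounded distance from the identity. By invariance of domain, it is a homeomorphism onto $\HH^m$.\qed

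\begin{thebibliography}{99}

\bibitem{Borisov} Yu.~F. Borisov, \emph{$C^{1,\alpha}$-isometric immersions of Riemannian spaces}, Dokl. Akad. Nauk SSSR 163 (1965).

\bibitem{CHI} W. Cao, J. Hirsch, D. Inauen, \emph{A Nash--Kuiper theorem for isometric immersions beyond Borisov's exponent}, arXiv:2503.13867.

\bibitem{CHIL} W. Cao, J. Hirsch, D. Inauen, M. Lewicka, \emph{Full flexibility of the Monge--Amp\`ere system in codimension $d_*-d+1$}, arXiv:2603.28909.

\bibitem{CI} W. Cao, D. Inauen, \emph{Rigidity and flexibility of isometric extensions}, Comment. Math. Helv. 99 (2024).

\bibitem{CS} W. Cao, L. Sz\'ekelyhidi Jr., \emph{Global Nash--Kuiper theorem for compact manifolds}, J. Differential Geom. 122 (2022).

\bibitem{CDS} S. Conti, C. De Lellis, L. Sz\'ekelyhidi Jr., \emph{$h$-principle and rigidity for $C^{1,\alpha}$ isometric embeddings}, in: Nonlinear Partial Differential Equations, Abel Symp. 7, Springer, 2012.

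\bibitem{DI} C. De Lellis, D. Inauen, \emph{$C^{1,\alpha}$ isometric embeddings of polar caps}, Adv. Math. 363 (2020).

\bibitem{DIS} C. De Lellis, D. Inauen, L. Sz\'ekelyhidi Jr., \emph{A Nash--Kuiper theorem for $C^{1,1/5-\delta}$ immersions of surfaces in $3$ dimensions}, Rev. Mat. Iberoam. 34 (2018); arXiv:1510.01934.

\bibitem{Gromov96} M. Gromov, \emph{Carnot--Carath\'eodory spaces seen from within}, in: Sub-Riemannian Geometry, Progr. Math. 144, Birkh\"auser, 1996.

\bibitem{Gromov17} M. Gromov, \emph{Geometric, algebraic, and analytic descendants of Nash isometric embedding theorems}, Bull. Amer. Math. Soc. 54 (2017).

\bibitem{Inauen} D. Inauen, \emph{Flexibility of codimension one $C^{1,\theta}$ isometric immersions}, arXiv:2603.08382.

\bibitem{IL} D. Inauen, M. Lewicka, \emph{Flexibility for the Monge--Amp\`ere system implies flexibility for isometric immersions into Riemannian manifolds}, arXiv:2611.24712.

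\bibitem{Kallen} A. K\"all\'en, \emph{Isometric embedding of a smooth compact manifold with a metric of low regularity}, Ark. Mat. 16 (1978).

\bibitem{Kuiper} N.~H. Kuiper, \emph{On $C^1$-isometric imbeddings I, II}, Indag. Math. 17 (1955).

\bibitem{Lewicka} M. Lewicka, \emph{Full flexibility of isometric immersions of metrics with low H\"older regularity in Poznyak theorem's dimension}, arXiv:2511.16305.

\bibitem{LL} M. Lewicka, H. Li, \emph{Flexibility of the isometric immersion system in arbitrary dimension and codimension and the energy scaling of prestrained thin films}, arXiv:2607.15838.

\bibitem{Nash} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. 60 (1954).

\bibitem{Schikorra} A. Schikorra, \emph{H\"older maps under Pfaffian constraints}, arXiv:2607.03667.

\bibitem{Shub} M. Shub, \emph{Endomorphisms of compact differentiable manifolds}, Amer. J. Math. 91 (1969).

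\bibitem{Tompkins} C. Tompkins, \emph{Isometric embedding of flat manifolds in Euclidean space}, Duke Math. J. 5 (1939).

\bibitem{Wall} C.~T.~C. Wall, \emph{All $3$-manifolds imbed in $5$-space}, Bull. Amer. Math. Soc. 71 (1965).

\bibitem{WY} S. Wenger, R. Young, \emph{Constructing H\"older maps to Carnot groups}, arXiv:1810.02700.

\bibitem{Whitney} H. Whitney, \emph{The singularities of a smooth $n$-manifold in $(2n-1)$-space}, Ann. of Math. 45 (1944).

\end{thebibliography}

\end{document}
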